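\documentclass[a4paper,12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheoremstyle{para}{9pt}{9pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{para}[theorem]{}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}\newcommand{\I}{\mathcal{I}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\git}{/\!\!/}\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\Or}{\mathrm{O}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\Mod}{mod}

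\title{Orthosymplectic BPS invariants across conifold points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wall-crossing in orthosymplectic Donaldson--Thomas theory compares stability conditions for one fixed duality. It stops at a conifold point, where a self-dual spherical object becomes massless and the duality changes by a spherical twist. We prove a formula for crossing such points. On any projective Calabi--Yau threefold, the orthosymplectic BPS invariants on the two sides agree in every rank, up to an explicit shift of the charge and, in one case, a twist by a sign character. As an application, we obtain a formula for flops of $(-1,-1)$-curves. No orientation data is required. The proof realizes Hori's orthogonal and symplectic dualities as isomorphisms of BPS sheaves, for arbitrary potentials.
\end{abstract}

\tableofcontents

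\section{Introduction}
\addtocounter{subsection}{1}

\begin{para}[Overview]
Orthosymplectic Donaldson--Thomas (DT) theory, introduced by Bu \cite{bu}, counts complexes on a Calabi--Yau threefold that carry an orthogonal or symplectic form. A basic question about such a theory is how it changes under a flop. For ordinary DT invariants, this was answered by Toda \cite{toda-flop,toda-gv} and Calabrese \cite{calabrese}. The two threefolds have the same derived category, and one crosses walls along a path that avoids the locus where a flopping curve becomes massless.

This method is not available in the orthosymplectic case. For a self-dual stability condition, the central charge of a self-dual object $S$ is real. The \emph{conifold locus} $Z(S)=0$ therefore has real codimension one, and cannot be avoided. Moreover, the flop equivalence does not commute with duality, so it does not identify the two moduli problems. Orientifold transitions of this kind have been studied in physics, for example in \cite{hhprw}.

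The goal of this paper is to compare the counts on the two sides of a conifold point.
\end{para}

\begin{para}[The setting]
Let $X$ be a smooth projective threefold with trivial canonical bundle, let $L$ be a line bundle, and let $\D=\mathrm{R}\mathcal{H}om(-,L)$. Fix a sign $\varepsilon$, so that self-dual objects are orthogonal complexes for $\varepsilon=1$ and symplectic complexes for $\varepsilon=-1$. Let $\A$ be the category of semistable objects of phase $0$ for a very general permissible self-dual stability condition, in the sense of \cite{bu}. More general categories are allowed in \S\ref{admissible}.

For each class $\theta$, we consider the \emph{BPS invariant} $\Omega_\theta(\A)\in\mathbb{Z}$. This is the Euler characteristic of the BPS sheaf of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo, and P\u{a}durariu \cite{bdikp}. We define it using canonical local orientations, so a global orientation need not exist. It equals the invariant $\mathrm{DT}^{\mathrm{sd}}_\theta$ of \cite{bu} if all self-dual objects of class $\theta$ are simple in $\A$.
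\end{para}

\begin{para}[Conifold points]
Let $S\in\A$ be a simple spherical object with $\D S\simeq S$. We say that $S$ has \emph{type} $\Or$ or $\Sp$ according as the self-dual objects $S^{\oplus N}$ have automorphism groups $\Or(N)$ or $\Sp(N)$. Crossing the conifold locus replaces $\A$ by its tilt $\A^+$ at $S$, and replaces $\D$ by $\D^+=T_S^{-1}\D$, where $T_S$ is the spherical twist.

Our main result, Theorem~\ref{global}, states in type $\Or$ that
\[
\Omega_\theta(\A)=\Omega_{\theta-[S]}(\A^+)\qquad\text{for all }\theta .
\]
In type $\Sp$, the formula depends on the parity of $\dim\Ext^1(E,S)$. For odd parity, the class shifts by $+[S]$. For even parity, the class is unchanged, and the local orientation is twisted by $\det\Ext^1(E,S)$. These are consequences of a pointwise statement, Theorem~\ref{local}, which identifies the stalks of the two BPS sheaves.
\end{para}

\begin{para}[Application to flops]
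Let $X\dashrightarrow X^+$ be a flop of disjoint $(-1,-1)$-curves $C_j$ with $L\cdot C_j=0$, and put $S_j=\cO_{C_j}(-1)[-1]$. We show in \S\ref{flops} that $\D^+$ can be taken to be the usual duality on $X^+$. For symplectic complexes, it follows that the series
\[
\sum_\theta\Omega_\theta\,q^\theta\Big/\prod_j\bigl(1+q^{[S_j]}\bigr),
\]
taken over all ranks and Chern classes, is the same for $\A$ on $X$ and for $\A^+$ on $X^+$. Orthogonal complexes satisfy the formula of type $\Sp$.
\end{para}

\begin{para}[Hori duality]
Near a semisimple object, the moduli stack is a critical locus modulo a group containing a factor $\Or(N)$ or $\Sp(N)$. We show that the local models on the two sides are related by the dualities of two-dimensional gauge theories proposed by Hori \cite{hori}. We then prove that dual models have isomorphic BPS sheaves, in Theorem~\ref{hori}.

A categorical form of Hori's symplectic duality was proved by Rennemo and Segal \cite{rs}. Our argument instead uses the Fourier transform of perverse sheaves on spaces of matrices, studied in \cite{bg,raicu}, and a stationary phase lemma in the spirit of \cite{dp}. The comparison of local models builds on the mutation theory of \cite{dwz,ky,ks}, in which we have to keep track of the dualities.
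\end{para}

\begin{para}[Scope]
We do not treat flops of more degenerate curves, and our formulae concern BPS invariants rather than the rational invariants of \cite{bu} in strictly semistable classes. The category $\A^+$ is constructed by tilting, and we do not prove that it always comes from a Bridgeland stability condition. For one-dimensional sheaves, both categories are the usual ones; see \S\ref{curves}.
\end{para}

\begin{para}[Conventions]
We work over $\C$. Constructible sheaves have rational coefficients and live in the analytic topology. The vanishing cycle functor $\phi_f$ is normalized to preserve perverse sheaves, with $\phi_0=\mathrm{id}$. Reductive groups are assumed to have component group killed by $2$. The group $\Sp(N)$ acts on $\C^N$, with $N$ even.
\end{para}

\section{BPS sheaves}

\subsection{Charts}

\begin{para}
A representation $V$ of a reductive group $G$ is \emph{symmetric} if $V\simeq V^*$ as representations of the identity component $G^\circ$. Write $\pi\colon[V/G]\to V\git G$ for the quotient map. A character $\xi\colon G\to\{\pm1\}$ defines a local system $\Q_\xi$ on $[V/G]$, and we put
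\[
\IC_\xi=\Q_\xi[\dim V-\dim G],\qquad \mathcal{P}_\xi=\pH^0(\pi_*\IC_\xi).
\]
We use the following known result. The splitting is due to Kinjo \cite{kinjo}, and the rest is the smallness theorem of \cite{bdikp}; see also \cite{hennecart}. The twisted form follows by taking isotypic parts in the statement for $G^\circ$.
\end{para}

\begin{theorem}\label{small}
If $V$ is symmetric, then $\pi_*\IC_\xi$ is the direct sum of its shifted perverse cohomology sheaves, and these vanish in negative degrees. The sheaf $\mathcal{P}_\xi$ is the intermediate extension of a local system from a dense open subset of the locus of closed orbits with finite stabilizer. It is zero if this locus is empty.
\end{theorem}

\begin{para}[Base change]
For a bounded below complex $\mathcal{F}$ on $[V/G]$, and a point $x$ with closed orbit, we have
\begin{equation}\label{stalk}
(\pi_*\mathcal{F})_{\pi(x)}\simeq\mathrm{R}\Gamma(BG_x,\mathcal{F}|_{BG_x}).
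\end{equation}
Indeed, by the slice theorem we may take $x=0$. Let $K\subset G$ be maximal compact, and let $U$ be a small $K$-invariant ball. The sets $GU$ are the preimages of a basis of neighbourhoods of $\pi(0)$. The fibres of $G\times^KU\to GU$ are sublevel sets of Kempf--Ness functions on $G/K$, so they are convex. Hence $[GU/G]$ and $[U/K]$ have the same cohomology with coefficients in $\mathcal{F}$, and we let $U$ shrink.

By \eqref{stalk}, $\pi_*$ commutes with restriction to closed subsets of $V\git G$. It therefore commutes with vanishing cycles of invariant holomorphic functions.
\end{para}

\begin{para}[BPS sheaves of charts]
A \emph{chart} is a triple $(V,G,f)$, where $V$ is symmetric, and $f$ is an invariant holomorphic function on a saturated neighbourhood of $0$, with $f(0)=0$ and $df(0)=0$. Let $o=\det V\otimes\det\mathfrak{g}$, a character with values $\pm1$. Define
\[
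\mathcal{B}_\xi(V,G,f)=\phi_f\mathcal{P}_{o\xi}\simeq\pH^0(\pi_*\phi_f\IC_{o\xi}).
\]
For trivial $\xi$, this is the BPS sheaf of $[\Crit(f)/G]$ for the orientation on which $G$ acts trivially. We call its stalk cohomology at $0$ the \emph{BPS stalk}, and write $b_\xi$ for the Euler characteristic of this stalk.
\end{para}

\subsection{Formal invariance}

\begin{lemma}\label{formal}
As a graded vector space, the BPS stalk depends only on $\xi$ and on the formal completion of the classical stack $[\Crit(f)/G]$ at $0$.
\end{lemma}

\begin{proof}
By the equivariant splitting lemma, we may write $V=V_0\oplus V_1$ and $f=f_0+q$, with $f_0\in\mathfrak{m}^3$ and $q$ a non-degenerate quadratic form on $V_1$. By Thom--Sebastiani, removing $V_1$ twists the vanishing cycles by $\det V_1$, and it changes $o$ by the same character. So it suffices to treat charts with $f\in\mathfrak{m}^3$.

An isomorphism of the formal stacks of two such charts identifies their groups, and gives an equivariant formal isomorphism of the representations matching the Jacobian ideals. By equivariant Artin approximation \cite{bm}, there is a convergent one. We are reduced to two functions $f_0,f_1$ on $V$ with the same Jacobian ideal $I$.

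We now use an equisingularity argument going back to Teissier \cite{teissier}. Put $\tilde f(x,s)=f_s(x)=(1-s)f_0(x)+sf_1(x)$. By Nakayama's lemma, the partial derivatives of $f_s$ generate $I$ for all $s$ in a cofinite subset $\Sigma\subset\C$ containing $0$ and $1$. The Bochnak--\L ojasiewicz inequality $|f_i|\le C|x|\,|df_i|$ gives
\[
|f_0(x)|+|f_1(x)|\le C'|x|\,|df_s(x)|
\]
near $x=0$, locally uniformly in $s\in\Sigma$. A real vector field $\partial$ on $\Sigma$ thus lifts to the vector field $\partial-(\partial\tilde f)\,\overline{\nabla f_s}/|\nabla f_s|^2$ on $\{\tilde f\ne0\}$. Its flow preserves $\tilde f$, and changes $|x|$ by a bounded factor in bounded time.

Consequently, the cohomology sheaves of $\phi_{\tilde f}\Q$ are locally constant along $\{0\}\times\Sigma$, and the restriction map $(\phi_{\tilde f}\Q)_{(0,s)}\to(\phi_{f_s}\Q)_0$ is an isomorphism. By \eqref{stalk}, both properties hold for $\pi_*\IC_{o\xi}$ in place of $\Q$. They pass to its direct summand $\mathcal{P}_{o\xi}$. As $\Sigma$ is connected, the lemma follows.
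\end{proof}

\section{Hori duality}

\subsection{Electric and magnetic charts}

\begin{para}\label{models}
Let $Z,W_1,\dots,W_m$ be symmetric representations of a reductive group $H$, and put $F_j=\dim W_j$. Assign a type to each $j$, and use the following notation:
\[
\begin{array}{c|ccc}
\text{type}&G_j(N_j)&P_j&N_j^+\\ \hline
\Or&\Or(N_j)&\mathrm{Sym}^2W_j^*&F_j+1-N_j\\
\Sp&\Sp(N_j)&\wedge^2W_j^*&2\lfloor F_j/2\rfloor-N_j
\end{array}
\]
Let $P=\bigoplus_jP_j$, let $B=Z\oplus P$, and let $(B,H,w)$ be a chart. Write $w=w(z,M)$, with $z\in Z$ and $M\in P$. For $N=(N_j)$, define the \emph{electric} and \emph{magnetic} charts
\begin{align*}
\mathsf{E}_N&=\Bigl(Z\oplus\textstyle\bigoplus_j\Hom(W_j,\C^{N_j}),\ H\times\prod_jG_j(N_j),\ w(z,a^\top a)\Bigr),\\
\mathsf{M}_N&=\Bigl(B\oplus\textstyle\bigoplus_j\Hom(W_j^*,\C^{N_j}),\ H\times\prod_jG_j(N_j),\ w(z,M)-\langle M,c^\top c\rangle\Bigr).
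\end{align*}
Here $a$ and $c$ are the new variables, and $a^\top a$ and $c^\top c$ are the pullbacks of the forms on the spaces $\C^{N_j}$.

The affine quotients of both critical loci embed in $B\git H$. This follows from the first fundamental theorem of invariant theory, together with the equation $c^\top c=\partial w/\partial M$ in the magnetic case. We set the BPS sheaf to be zero if some $N_j<0$.
\end{para}

\begin{theorem}\label{hori}
For every character $\xi\colon H\to\{\pm1\}$, there is an isomorphism
\[
\mathcal{B}_\xi(\mathsf{E}_N)\simeq\mathcal{B}_{\xi^+}(\mathsf{M}_{N^+}),
\qquad
\xi^+=\xi\cdot\prod_{j\text{ of type }\Sp}(\det W_j)^{F_j+1},
\]
of perverse sheaves on the open subset of $B\git H$ where $w$ is defined.
\end{theorem}

We prove this in \S\ref{pfhori}.

\begin{example}
Take $H$ trivial, $Z=0$, one index of type $\Or$ with $F=1$, and $w=M^n$ with $n\ge2$. For $N=0,1,2$, the electric stalks have dimensions $1,n,n-1$. The middle one is the anti-invariant vanishing cohomology of $a^{2n}$. The magnetic stalks have dimensions $n-1,n,1$, and the middle one is the anti-invariant vanishing cohomology of $M^n-Mc^2$. Thus the theorem relates singularities of types $A_{2n-1}$ and $D_{n+1}$, and the two critical loci are not isomorphic.
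\end{example}

\subsection{Fourier transforms}

\begin{para}
Consider one index $j$, which we drop from the notation. Let
\[
\rho\colon[\Hom(W,\C^N)/G(N)]\longrightarrow P,\qquad a\longmapsto a^\top a .
\]
Let $\kappa=\det^{F+N-1}$, the restriction of $o$ to $G(N)$, and define $\I_N=\pH^0(\rho_*\IC_\kappa)$.

By Theorem~\ref{small}, for $N\le F$ this is the intermediate extension of the local system defined by $\kappa$ on the orbit of forms of rank $N$. In type $\Or$, the sheaf $\I_{F+1}$ is $\Q_P[\dim P]$, as the generic stabilizer is $\Or(1)$ and $\kappa$ is trivial. All other $\I_N$ vanish. Thus $\I_N\ne0$ exactly when $N,N^+\ge0$. Let $\I'_N$ be the analogous sheaves on $P^*$.
\end{para}

\begin{lemma}\label{fourier}
The Fourier--Sato transform exchanges $\I_N$ and $\I'_{N^+}$, equivariantly for $\mathrm{GL}(W)$.
\end{lemma}

\begin{proof}
Assume $N,N^+\ge0$. The case $N=0$ is the transform of a skyscraper sheaf, so let $N>0$. By Verdier duality, $\rho_!\IC_\kappa$ lies in non-positive perverse degrees, with top cohomology $\I_N$. The Fourier transform $\mathfrak{F}$ is perverse exact, and $\mathfrak{F}\I_N$ is simple and equivariant. It is therefore the intermediate extension from the unique orbit $O$ on which $\mathfrak{F}\rho_!\IC_\kappa$ has cohomology in degree $-\dim O$, with that cohomology as its local system.

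Let $\gamma\in P^*$ have rank $r$. The quadratic form $q(a)=\langle a^\top a,\gamma\rangle$ has rank $Nr$. The group $H_c^*(\{\operatorname{Re}q\le0\})$ is one-dimensional and lies in degree $2NF-Nr$. The group $G(N)\times G(r)$ acts on it by $\det^r\boxtimes\det^N$. The compactly supported cohomology of $BG(N)$ with coefficients in a character lies in degrees at most $-2\dim G(N)$, and reaches this degree if the character is trivial. Hence the stalk of $\mathfrak{F}\rho_!\IC_\kappa$ at $\gamma$ has one-dimensional cohomology in degree
\[
N(F-r)-\dim G(N)-\dim P
\]
whenever $\kappa\cdot\det^r$ is trivial.

Take $r=N^+$. In type $\Or$, we have $\kappa\cdot\det^r=\det^{2F}=1$ and $F-r=N-1$. Then $N(F-r)-\dim G(N)=\binom N2$, which is the codimension of the orbit of $\gamma$. The local system is given by $\det^N=\det^{F+N^+-1}$, as required. In type $\Sp$, the corank $e=F-r$ is $N$ or $N+1$. In both cases $Ne-\binom{N+1}2=\binom e2$, which is again the codimension.
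\end{proof}

\begin{lemma}\label{phase}
Let $\mathcal{J}$ be a simple $\prod_j\mathrm{GL}(W_j)$-equivariant perverse sheaf on $P^*$, with Fourier transform $\I$ on $P$. Identify $B$ with the graph $\gamma=\partial w/\partial M$ in $B\times P^*$. Then there is an $H$-equivariant isomorphism
\[
\phi_{w-\langle M,\gamma\rangle}\bigl(\Q_B[\dim B]\boxtimes\mathcal{J}\bigr)\simeq\phi_w\bigl(\Q_Z[\dim Z]\boxtimes\I\bigr).
\]
\end{lemma}

\begin{proof}
The left-hand side is supported on the graph, since elsewhere the function is a submersion in the variable $M$. It suffices to compute its pushforward to $B$. We may ignore shifts, since both sides are perverse.

Embed $B\times P^*$ as the affine part of the hypersurface
\[
Y=\{\langle M,\gamma\rangle=v\gamma_0\}\subset B\times\C_v\times\mathbb{P}(P^*\oplus\C),
\]
and extend $\mathcal{J}$ by zero to the projective space. The function becomes $w-v$. Along $\gamma_0=0$, the projection $Y\to\mathbb{P}(P^*\oplus\C)$ is smooth, and $\partial/\partial v$ is tangent to its fibres. So $w-v$ has no vanishing cycles there. By proper pushforward, the left-hand side is $\phi_{w-v}(\Q_Z\boxtimes\mathcal{R})$, where $\mathcal{R}$ is the compactly supported pushforward of $\Q_P\boxtimes\mathcal{J}$ along
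\[
P\times P^*\longrightarrow P\times\C_v,\qquad(M,\gamma)\longmapsto(M,\langle M,\gamma\rangle).
\]

Since $\mathcal{J}$ is simple, it is equivariant for scaling, up to a twist by a rank one local system $\mathcal{L}$ on $\C^\times$ of order at most $2$. The same holds for $\mathcal{R}$ and the scaling of $v$. Let $r\colon P\times\C\to P$ be the projection. Then $r_*\mathcal{R}\simeq\mathcal{R}|_{v=0}$, which vanishes if $\mathcal{L}$ is non-trivial. In either case we obtain a triangle
\[
r^*r_*\mathcal{R}\longrightarrow\mathcal{R}\longrightarrow\mathcal{G}\boxtimes\iota_!\mathcal{L},
\]
where $\iota\colon\C^\times\to\C$ and $\mathcal{G}$ is a complex on $P$.

By definition, $\I=r_!(\mathcal{R}|_{\operatorname{Re}v\le0})$. This operation kills the first term of the triangle and sends the third to $\mathcal{G}$, so $\mathcal{G}\simeq\I$. The functor $\phi_{w-v}$ also kills the first term. Finally, $\phi_{-v}(\iota_!\mathcal{L})$ is one-dimensional, so the Thom--Sebastiani theorem \cite{massey} gives the result. Every step is $H$-equivariant, since $H$ acts trivially on $v$.
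\end{proof}

\begin{para}[Proof of Theorem~\ref{hori}]\label{pfhori}
We now use $\rho$, $\I_N$, and $\I'_N$ for the products over $j$. Put
\[
\psi=\xi\cdot\det Z\cdot\det\mathfrak{h}\cdot\textstyle\prod_j(\det W_j)^{N_j}.
\]
For an equivariant complex $\mathcal{F}$ on $P$, let $\Pi(\mathcal{F})$ be the pushforward of $(\Q_Z\boxtimes\mathcal{F})\otimes\Q_\psi[\dim Z-\dim H]$ from $[B/H]$ to $B\git H$. The complex $\pi_*\IC_{o\xi}$ of the electric chart is $\Pi(\rho_*\IC_\kappa)$.

We claim that $\Pi$ sends $\prod_j\mathrm{GL}(W_j)$-equivariant perverse sheaves to non-negative perverse degrees. There are finitely many simple ones. Each has the form $\pH^0(\rho_*\IC_{\kappa'})$ for some ranks $N'$ and character $\kappa'$. Let $e$ be the lowest degree occurring in their images, and choose one that attains it. The higher truncation of $\rho_*\IC_{\kappa'}$ contributes only in degrees greater than $e$, so $\pH^e\Pi(\rho_*\IC_{\kappa'})\ne0$. Theorem~\ref{small} gives $e\ge0$, proving the claim.

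It follows that $\mathcal{P}_{o\xi}=\pH^0\Pi(\I_N)$. Thus $\mathcal{B}_\xi(\mathsf{E}_N)$ is $\pH^0$ of the pushforward to $B\git H$ of the perverse sheaf $\phi_w(\Q_Z\boxtimes\I_N)\otimes\Q_\psi$, where we omit shifts. The same argument describes $\mathcal{B}_{\xi^+}(\mathsf{M}_{N^+})$ in terms of $\phi_{w-\langle M,\gamma\rangle}(\Q_B\boxtimes\I'_{N^+})\otimes\Q_{\psi^+}$, with
\[
\psi^+=\xi^+\cdot\det Z\cdot\det\mathfrak{h}\cdot\textstyle\prod_j\det P_j\cdot(\det W_j)^{N_j^+}.
\]
In both types, $\det P_j=(\det W_j)^{F_j+1}$. In type $\Or$ we have $N_j+N_j^+=F_j+1$, and in type $\Sp$ both $N_j$ and $N_j^+$ are even. Hence $\psi^+=\psi$, and Lemmas~\ref{fourier} and~\ref{phase} complete the proof. \qed
\end{para}

\section{Conifold points}

\subsection{BPS invariants}

\begin{para}[Admissible categories]\label{admissible}
Fix $X,L,\varepsilon$ as in the introduction. A subcategory $\A\subset\mathrm{D}^{\mathrm b}(X)$ is \emph{admissible} if it is the extension closure of a family of objects $E_i$, permuted by $\D$, such that
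\[
\Ext^{<0}(E_i,E_l)=0,\qquad\dim\Hom(E_i,E_l)=\delta_{il},\qquad\mathrm{ch}(\D E_i)=\mathrm{ch}(E_i).
\]
It is abelian of finite length, with simple objects $E_i$. The objects of phase $0$ for a very general self-dual stability condition form such a category, since the kernel of the imaginary part of its central charge consists of self-dual classes.

A deformation of an object over a local Artin ring $A$ is a flat $A$-module object $Y$ of $\A$, and its dual family is $\Hom_A(A^*,\D Y)$. So formal neighbourhoods in the stack of self-dual objects depend only on the abelian category with duality $(\A,\D)$.
\end{para}

\begin{lemma}\label{quiver}
Choose finitely many simple objects $E_i\in\A$, permuted by $\D$, generating an abelian category $\A_0$ and a triangulated category $\mathcal{D}_0$. There is a self-dual quiver with a self-dual convergent potential, having only terms of length at least three, with the following properties.
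\begin{enumerate}
\item[(i)] $\mathcal{D}_0$ is equivalent to the finite-dimensional derived category of the complete Ginzburg algebra $\Gamma$.
\item[(ii)] This restricts to an equivalence of categories with duality between $\A_0$ and the category $\Mod J$ of nilpotent modules over the Jacobi algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
Without dualities, this is the standard Ext quiver construction \cite[\S8.1]{ks}. One represents $E_i$ by bounded complexes $\mathcal{E}_i$ of Hermitian vector bundles, and applies homotopy transfer to the Dolbeault algebra of $\mathcal{E}nd(\bigoplus\mathcal{E}_i)$. Convergence follows from the estimates on the Green operator in \cite{toda-ext}. The construction is functorial for isometries. It therefore suffices to choose the complexes and metrics so that $\D$ permutes them strictly. Minus the transpose then preserves the Chern--Simons functional and all the transfer data.

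For a pair $E_i\not\simeq\D E_i$, choose dual complexes. If $E_i\simeq\D E_i$, we use the construction of \cite{balmer}. Represent the isomorphism by a symmetric or antisymmetric chain map $\mathcal{E}\to\D\mathcal{E}$. Its cone is acyclic. The image of the middle differential
\[
\mathcal{E}^0\oplus(\D\mathcal{E})^{-1}\longrightarrow\mathcal{E}^1\oplus(\D\mathcal{E})^0
\]
is thus a vector bundle with a non-degenerate form. Placing it between $\mathcal{E}^{<0}$ and $(\D\mathcal{E})^{>0}$ gives a strictly self-dual representative of $E_i$. Compatible metrics exist by reduction to a maximal compact subgroup.
\end{proof}

\begin{para}[Invariants]
Let $E\in\A$ be semisimple. A self-dual structure on $E$, if one exists, is unique up to isometry. Let $G$ be its isometry group, let $V$ be the space of self-dual quiver representations, and let $f$ be the trace of the potential. By Lemma~\ref{quiver}, $[\Crit(f)/G]$ models the formal neighbourhood of $E$.

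The representation $V$ is symmetric. Indeed, each weight summand of the adjoint complex of $E$ has $\mathrm{ch}_1=\mathrm{ch}_3=0$, so its Euler characteristic vanishes. Serre duality then gives $\dim V_\lambda-\dim V_{-\lambda}=\dim\mathfrak{g}_\lambda-\dim\mathfrak{g}_{-\lambda}=0$ for every weight $\lambda$. So $(V,G,f)$ is a chart, and Lemma~\ref{formal} defines integers $b_\xi(E)$. We put
\[
\Omega_\theta(\A)=\int b_1(E)\,d\chi ,
\]
integrating over isomorphism classes of semisimple self-dual objects of class $\theta$, with respect to the na\"ive Euler characteristic of \cite{joyce}.

We assume from now on that the objects of $\A$ of each class form an open substack of finite type with a good moduli space. This holds for permissible stability conditions; see \cite{bu,bu-proper}. The stack of self-dual objects then has algebraic charts \'etale locally over its good moduli space \cite{ahr,bdikp}. The character $o$ is compatible with passing to slices, so the functions $b_\xi$ are constructible along each stratum of constant stabilizer. In particular, the integral is defined.
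\end{para}

\subsection{Adjacent dualities}

\begin{para}\label{adjacent}
Let $S_1,\dots,S_m$ be distinct simple objects of $\A$ with $\D S_j\simeq S_j$ and $\Ext^1(S_j,S_l)=0$ for all $j,l$. They are spherical and mutually orthogonal. Let $T$ be the composite of their twists. Put $u_j=1$ if $S_j$ has type $\Or$, and $u_j=-1$ if it has type $\Sp$.

A duality $\D^+$ on $\mathrm{D}^{\mathrm b}(X)$, with a natural transformation $\mu\colon\D^+\Rightarrow\D$, is \emph{adjacent} to $\D$ if the following conditions hold.
\begin{enumerate}
\item[(i)] $\D^+\simeq T^{-1}\D$, and the cone of each $\mu_Y$ is a direct sum of shifts of the $S_j$.
\item[(ii)] The maps $\Hom(Y,\D^+Y')\to\Hom(Y,\D Y')$ commute with transposition.
\item[(iii)] $S_j[1]$ has the same type for $\D^+$ as $S_j$ has for $\D$.
\end{enumerate}
\end{para}

\begin{lemma}\label{exists}
An adjacent duality exists.
\end{lemma}

\begin{proof}
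Let $\beta(Y,Y')=\RHom(Y,\D Y')$, and let $\beta^+(Y,Y')$ be the fibre of the restriction map
\[
\beta(Y,Y')\longrightarrow\bigoplus_j\RHom(S_j,Y)^*\otimes\RHom(S_j,Y')^*\otimes H^3\beta(S_j,S_j)[-3].
\]
This map commutes with transposition, so $\beta^+$ is a symmetric bilinear functor. By Serre duality it is represented by $T^{-1}\D$. This is an anti-equivalence, hence a duality, and (i) and (ii) follow.

Transposition acts on $H^3\beta(S_j,S_j)$ by $u_j$, because it preserves the trace. The line $H^{-2}\beta^+(S_j,S_j)$ is the tensor product of this line with the square of the odd line $\Ext^3(S_j,S_j)^*$, so the sign on it is $-u_j$. Shifting both arguments by one changes the sign again, which proves (iii).
\end{proof}

\begin{para}[The tilted category]\label{tilt}
For a semisimple $E\in\A$ with no summand $S_j$, form the universal extension
\[
0\longrightarrow\bigoplus_j\Ext^1(E,S_j)^*\otimes S_j\longrightarrow E^+\longrightarrow E\longrightarrow0 .
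\]
The tilt $\A^+$ consists of objects with $H^{-1}$ a sum of the $S_j$, with $H^0\in\A$ having no quotient $S_j$, and with no other cohomology. It is abelian of finite length. Its simple objects are the $S_j[1]$, and the $E^+$ for the remaining simple objects $E\in\A$; see \cite{koenig}.

We have $\Ext^n(S_j,E^+)=0$ for $n\ne0,1$. The triangle defining $T$ therefore shows that $TE^+$ is the universal extension of $\bigoplus_j\Ext^1(S_j,E)\otimes S_j$ by $E$. Hence $\D^+(E^+)\simeq(\D E)^+$, and $\D^+$ preserves $\A^+$.

The Serre quotients of $\A$ by the $S_j$ and of $\A^+$ by the $S_j[1]$ coincide. By (i) and (ii), $\mu$ identifies the dualities induced on this common quotient. So self-dual structures on $E$ and on $E^+$ correspond, and have the same isometry group. Finally,
\begin{equation}\label{sameW}
\Ext^1(E^+,S_j[1])\simeq\Ext^2(E,S_j)\simeq\Ext^1(E,S_j)^*
\end{equation}
for self-dual $E$.
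\end{para}

\subsection{The crossing formula}

\begin{theorem}\label{local}
Let $\D^+$ be adjacent to $\D$. Let $E\in\A$ be a semisimple self-dual object with no summand $S_j$, and with isometry group $H$. Put $W_j=\Ext^1(E,S_j)^*$, and define $N^+$ and $\xi^+$ as in \S\ref{models} and Theorem~\ref{hori}. Then the BPS stalks of
\[
E\oplus\bigoplus_jS_j^{\oplus N_j}\in\A
\qquad\text{and}\qquad
E^+\oplus\bigoplus_jS_j[1]^{\oplus N_j^+}\in\A^+,
\]
twisted by $\xi$ and $\xi^+$ respectively, are isomorphic as graded vector spaces. If a multiplicity on one side is negative, the stalk on the other side is zero.
\end{theorem}

\begin{para}
To state the global form, write $F_j$ for the dimension of $\Ext^1(-,S_j)$ and $\delta_j$ for its determinant character. For $p,\eta\in\{0,1\}^m$, let $\Omega^\eta_{\theta,p}(\A)$ be the integral of $b_\xi$, with $\xi=\prod_j\delta_j^{\eta_j}$, over the objects of class $\theta$ with $F_j\equiv p_j\pmod 2$. Thus $\Omega_\theta=\sum_p\Omega^0_{\theta,p}$. Use $S_j[1]$ in place of $S_j$ for $\A^+$.
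\end{para}

\begin{theorem}\label{global}
The invariants of $(\A^+,\D^+)$ are well defined, and
\[
\Omega^\eta_{\theta,p}(\A)=\Omega^{\eta^+}_{\theta^+,p}(\A^+),
\qquad
\theta^+=\theta-\sum_{j\text{ of type }\Or}[S_j]+\sum_{j\text{ of type }\Sp}p_j[S_j].
\]
Here $\eta_j^+=\eta_j$ in type $\Or$, and $\eta_j^+\equiv\eta_j+p_j+1\pmod2$ in type $\Sp$.
\end{theorem}

Both theorems are proved in \S\ref{pfmain}. The main step is to identify the local model of $(\A^+,\D^+)$ with the magnetic chart.

\begin{para}[Mutation]
Apply Lemma~\ref{quiver} to the simple summands $E_i$ of $E$ and the objects $S_j$. Call the vertices $i$ \emph{ordinary}. There are no arrows among the other vertices, so we treat them together as one vertex $k$, whose spaces are graded by $j$. We also write $S=\bigoplus_jS_j$ and $u=(u_j)$.

Given vector spaces $Y_i$ at the ordinary vertices, put $W=\bigoplus_{i\to k}Y_i$ and $W'=\bigoplus_{k\to i}Y_i$. A quiver representation consists of maps $z$ among the $Y_i$, and maps $W\xrightarrow{a}Y_k\xrightarrow{b}W'$. The trace of the potential is $w(z,ba)$, where $w(z,M)$ is a convergent series with no linear terms. Put $\gamma=\partial w/\partial M\colon W'\to W$. The duality exchanges $W$ and $W'^*$, and sends $(a,b)$ to $(b^\top,ua^\top)$.

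Let $J'$ be the Jacobi algebra of the premutation at $k$, as in \cite{dwz}. Its modules have maps $z$, $M\colon W\to W'$, and $W'\xrightarrow{c}Y'_k\xrightarrow{d}W$. The potential is $w(z,M)-\operatorname{tr}(Mdc)$, so the relations are
\[
\partial w/\partial z=0,\qquad dc=\gamma,\qquad Md=0,\qquad cM=0 .
\]
The rule $(M,c,d)\mapsto(uM^\top,ud^\top,c^\top)$ defines a duality $\D'$ on $\Mod J'$, with sign $u$ at $k$.

A $J'$-module $Y$ defines a dg $\Gamma$-module $\tilde Y$. It has the same ordinary spaces, and the complex $Y'_k\xrightarrow{d}W$ in degrees $-1,0$ at $k$. We set $a=\mathrm{id}$ and $b=M$. The generator $b^*$ of degree $-1$ dual to $b$ acts by $c$, and the other generators of negative degree act by zero. The relations above are exactly the conditions for this to be a dg module.

The next lemma is a form of the theorem of Keller and Yang \cite{ky}. We include a proof, since our quivers have loops and $2$-cycles.
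\end{para}

\begin{lemma}
The functor $Y\mapsto\tilde Y$ is an equivalence $\Mod J'\simeq\A_0^+$.
\end{lemma}

\begin{proof}
Represent an object of $\A_0^+$ by a dg module $K$ in degrees $-1,0$, with differential $\partial$. Write $W^{-1}\to W^0$ for the sum of its ordinary complexes over the arrows into $k$. Replace $K_k$ by
\[
W^0\times_{K_k^0}K_k^{-1}\longrightarrow W^0 .
\]
Let $a$ act by the identity on $W^0$ and by $(\partial,a)$ on $W^{-1}$. Let $b^*$ act by $(\gamma,b^*)$, and let the generators leaving $k$ act through $K_k$. The relations $\partial b^*=a\gamma$ and $\partial a^*=\gamma b$ in $\Gamma$ show that this is a dg module. It maps quasi-isomorphically to $K$, since $W^0\to H^0(K_k)$ is surjective.

Next, $\partial$ is injective on each $K_i^{-1}$. The spaces $K_i^{-1}\oplus\partial K_i^{-1}$ and their images under $a$ form an acyclic dg submodule. The quotient has the form $\tilde Y$.

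This construction is functorial, sends quasi-isomorphisms to isomorphisms, and fixes each $\tilde Y$. Morphisms in $\A_0^+$ are roofs of dg modules in degrees $-1,0$, so we have obtained a quasi-inverse.
\end{proof}

We now have two dualities $\D'$ and $\D^+$ on $\A_0^+$. On the quotient category of \S\ref{tilt}, both are identified with $\D$, compatibly with biduality.

\begin{lemma}\label{lift}
If $Y\in\A_0^+$ has no subobject $S_j[1]$, then this identification lifts to an isomorphism $\D'Y\simeq\D^+Y$ in $\A_0^+$.
\end{lemma}

\begin{proof}
The hypothesis says that $d$ is injective for $Y$. So $Y$ also lies in $\A_0$, with the space $W/\operatorname{im}d$ at $k$. Now let $M,c,d$ denote the maps of $\D'Y$, so that $c$ is surjective. The $J$-module $\D Y$ has the space $\ker c\subset W'$ at $k$, with $a=M$ and $b$ the inclusion. The identity at the ordinary vertices and $M$ at $k$ define a morphism $\mu'\colon\D'Y\to\D Y$ in $\mathcal{D}_0$.

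We claim that $\mu'$ induces zero on $\Ext^n(S,-)$ for all $n$. The target vanishes for $n\le0$, since $b$ is injective. The source vanishes for $n\ge2$, by Serre duality and the surjectivity of $c$. For $n=1$, use the standard resolution of $S$ \cite{ky}. It computes $\RHom(S,K)$ as the total complex of
\[
K_k\xrightarrow{b}W'\xrightarrow{\gamma}W\xrightarrow{a}K_k,
\]
with further components given by the generators of negative degree. For $K=\D'Y$, a cocycle of degree one is a vector of $W'$ killed by $b^*=c$. Its image in the complex for $\D Y$ lies in $\ker c=\operatorname{im}b$, so it is a coboundary. This proves the claim.

By Serre duality, $\mu'$ also induces zero on $\Ext^*(-,S)$. By \S\ref{adjacent}~(i), it lifts along $\mu$ to a morphism $\D'Y\to\D^+Y$, which induces the given identification in the quotient category. Since $\D^+Y$ has no quotient $S_j[1]$, the lift is surjective. Both objects have the same length as $Y$, so it is an isomorphism.
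\end{proof}

\begin{lemma}\label{same}
The stacks of self-dual objects for $\D'$ and $\D^+$ have isomorphic formal neighbourhoods at each semisimple self-dual object.
\end{lemma}

\begin{proof}
We first compare the actions of the two dualities on simple objects and their extension groups. The quotient category gives isomorphisms $\D'E_i^+\simeq\D^+E_i^+$, compatible with biduality. The quotient functor is fully faithful on objects with no composition factor $S_j[1]$. Hence the two dualities agree on each $\Ext^1(E_i^+,E_l^+)$.

Choose an isomorphism $\D'(S_j[1])\simeq\D^+(S_j[1])$. It is compatible with biduality by \S\ref{adjacent}~(iii). With $R=\bigoplus_iE_i^+$, the dualities now give two linear isomorphisms
\[
\Ext^1(S_j[1],R)\longrightarrow\Ext^1(\D'R,\D'(S_j[1])).
\]
Apply Lemma~\ref{lift} to the extension defined by any non-zero vector. It shows that the two images of this vector are proportional. The two linear maps are therefore proportional, and we rescale our choice to make them equal. They then agree on $\Ext^1(R,S_j[1])$ as well, since both dualities are involutions.

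At a semisimple self-dual object $Y$, each duality gives an action of the same reductive group $\Aut(Y)\rtimes\mathbb{Z}_2$ on the miniversal deformation ring of $Y$. We have shown that the actions agree on $\mathfrak{m}/\mathfrak{m}^2$. They are thus conjugate, by induction on the order and the vanishing of $H^1$ for reductive groups. The formal neighbourhood in the self-dual stack is the $\mathbb{Z}_2$-fixed locus of the miniversal space, modulo the isometry group of $Y$. The lemma follows.
\end{proof}

\begin{para}[Proof of Theorems~\ref{local} and~\ref{global}]\label{pfmain}
Let $Z$ be the space of self-dual maps $z$ with the dimension vector of $E$. It is symmetric, being the representation in the chart of $E$. Each $W_j$ is symmetric, because $\chi(E_i,S_j)=0$.

For a self-dual $J$-module, we have $W'=W^*$ and $b=a^\top$. So the formal neighbourhood of $E\oplus\bigoplus_jS_j^{\oplus N_j}$ is given by $\mathsf{E}_N$. For a self-dual $J'$-module, $M$ lies in $P$ and $d$ is the transpose of $c$, up to a sign that can be absorbed in $c$. By Lemma~\ref{same}, the formal neighbourhood of $E^+\oplus\bigoplus_jS_j[1]^{\oplus N_j^+}$ is given by $\mathsf{M}_{N^+}$, for the same $w$. Theorem~\ref{local} now follows from Theorem~\ref{hori} and Lemma~\ref{formal}.

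For Theorem~\ref{global}, the correspondence of Theorem~\ref{local} is a bijection between the supports of the two weight functions, and preserves the weights. By \eqref{sameW}, it preserves $F_j$ and $\delta_j$. It changes the class by $\sum_j(F_j-N_j^+-N_j)[S_j]$, where the coefficient is $-1$ in type $\Or$ and $p_j$ in type $\Sp$.

Stratify the semisimple self-dual objects of class $\theta$ so that the groups $\Hom(S_j,-)$ and $\Ext^1(-,S_j)$ form vector bundles. On each stratum, one can split off the copies of $S_j$ and form the universal extension in families. The bijection is thus given piecewise by morphisms of stacks. It takes constructible sets to constructible sets with the same na\"ive Euler characteristic \cite{joyce}. Hence the integrals for $\A^+$ are defined, and have the stated values. \qed
\end{para}

\section{Applications}

\subsection{Flops}\label{flops}

\begin{para}
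Let $X\dashrightarrow X^+$ be a flop of smooth projective Calabi--Yau threefolds along disjoint $(-1,-1)$-curves $C_j$, with flopped curves $C_j^+$. Let $g\colon\tilde X\to X$ and $g^+\colon\tilde X\to X^+$ be the common blow-up, with exceptional divisor $D$. Assume $L\cdot C_j=0$, and let $L^+$ be the corresponding line bundle on $X^+$. Put
\[
S_j=\cO_{C_j}(-1)[-1],\qquad S_j^+=\cO_{C_j^+}(-1)[-1].
\]
The functors $\Psi=\mathrm{R}g_*\mathrm{L}g^{+*}$ and $\Psi^+=\mathrm{R}g^+_*\mathrm{L}g^*$ are equivalences \cite{bo}. They satisfy $\Psi S_j^+\simeq S_j[1]$ and $\Psi\Psi^+\simeq T^{-1}$ \cite{toda-twist}.
\end{para}

\begin{theorem}\label{flop}
The usual duality $\D_{X^+}$ defined by $(L^+,\varepsilon)$, transported by $\Psi$, is adjacent to $\D$. The objects $S_j$ have type $\Or$ if $\varepsilon=-1$, and type $\Sp$ if $\varepsilon=1$.

Consequently, whenever the $S_j$ are simple objects of $\A$, Theorem~\ref{global} relates the invariants of $\A$ on $X$ to those of $\Psi^{-1}\A^+$ on $X^+$. For symplectic complexes, it reads
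\[
\frac{\sum_\theta\Omega_\theta(\A)\,q^\theta}{\prod_j(1+q^{[S_j]})}
=\frac{\sum_\theta\Omega_\theta(\Psi^{-1}\A^+)\,q^{\Psi\theta}}{\prod_j(1+q^{\Psi[S_j^+]})},
\]
as an identity of formal series after clearing denominators.
\end{theorem}

\begin{proof}
A pairing $Y\otimes Y'\to L^+$ induces a pairing $\Psi Y\otimes\Psi Y'\to\Psi L^+=L$, compatibly with transposition. This defines $\mu\colon\Psi\D_{X^+}\Rightarrow\D\Psi$, satisfying \S\ref{adjacent}~(ii).

Both blow-ups have relative canonical bundle $\cO(D)$. Grothendieck duality gives
\[
\D\Psi Y\simeq\mathrm{R}g_*\bigl(\mathrm{L}g^{+*}\D_{X^+}Y\otimes\cO(D)\bigr)\simeq(\Psi^+)^{-1}\D_{X^+}Y,
\]
so that $\Psi\D_{X^+}\Psi^{-1}\simeq\Psi\Psi^+\D\simeq T^{-1}\D$. Under the first isomorphism, $\mu$ is induced by $\cO\to\cO(D)$. The cokernel of this map is $\cO(-1,-1)$ on each $C_j\times C_j^+$. By the K\"unneth formula, the cone of $\mu$ is a sum of shifts of the $S_j$, which proves (i).

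Near a point of $C_j$, the object $S_j$ is a Koszul complex $\cO\to\cO^2\to\cO$ in degrees $-1,0,1$. Its self-duality is given by the wedge product, which is alternating on the middle term. This determines its type. The same calculation applies to $S_j^+$, proving (iii).

The displayed identity is Theorem~\ref{global} in type $\Or$, since $\Psi[S_j^+]=-[S_j]$.
\end{proof}

\subsection{One-dimensional sheaves}\label{curves}

\begin{para}
Take $L=\cO_X$. Let $\A_X$ consist of the objects $E[-1]$, where $E$ is a semistable one-dimensional sheaf with $\chi(E)=0$. This category is admissible, has good moduli spaces, and is independent of the polarization. For $\varepsilon=-1$, its self-dual objects include theta characteristics on curves in $X$. Write $\Omega_\beta(X)$ for the invariant of the curve class $\beta$.
\end{para}

\begin{corollary}
We have $\Psi\A_{X^+}=\A_X^+$. In particular, for $\varepsilon=-1$,
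\[
\Omega_\beta(X)=\Omega_{\beta^++\sum_j[C_j^+]}(X^+),
\]
where $\beta\mapsto\beta^+$ is the usual identification of curve classes, sending $[C_j]$ to $-[C_j^+]$.
\end{corollary}

\begin{proof}
Consider Bridgeland's perverse sheaves \cite{bridgeland} with support of dimension at most one. In any of the abelian categories below, call an object semistable if it has $\chi=0$ and all its subobjects have $\chi\le0$.

The category ${}^0\mathrm{Per}(X)$ is a tilt of coherent sheaves at a torsion-free class whose non-zero objects have $\chi<0$. This tilt does not change the semistable objects, which therefore form $\A_X[1]$.

The category ${}^{-1}\mathrm{Per}(X)$ is the tilt of ${}^0\mathrm{Per}(X)$ at the simple objects $\cO_{C_j}(-1)$. These have $\chi=0$, so semistability depends only on the image in the common Serre quotient. The semistable objects of ${}^{-1}\mathrm{Per}(X)$ thus form $\A_X^+[1]$.

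Finally, $\Psi$ sends ${}^0\mathrm{Per}(X^+)$ onto ${}^{-1}\mathrm{Per}(X)$ and preserves $\chi$ \cite{bridgeland}. Now apply Theorem~\ref{flop}.
\end{proof}

\subsection{The structure sheaf}

\begin{para}
Suppose that $H^1(\cO_X)=0$ and $L=\cO_X$, and that $\cO_X$ is a simple object of $\A$. It is spherical, and has type $\Or$ for orthogonal complexes. Lemma~\ref{exists} and Theorem~\ref{global} then give
\[
\Omega_\theta(\A)=\Omega_{\theta-[\cO_X]}(\A^+).
\]
Thus the orthogonal BPS invariants continue through the conifold point at which $\cO_X$ becomes massless, with the rank lowered by one. This applies also to threefolds with no flops, such as the quintic.
\end{para}

\end{document}
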